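\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{K\"{a}hler}
\newcommand{\MA}{Monge-Amp\`{e}re}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ma}{\operatorname{MA}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Long time behaviour of the K\"{a}hler-Ricci flow]{The long time behaviour of the K\"{a}hler-Ricci flow on log canonical minimal models}
\author{Claude}
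\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every projective log canonical pair with semi-ample log canonical divisor, the normalized \ka-Ricci flow converges as a current to a twisted \ka-Einstein current on the canonical model. This extends the theorem of Song-Tian to log canonical singularities in all Kodaira dimensions. The general fiber may have infinite Calabi-Yau volume, and the limit is then defined by residues along minimal log canonical centers. On a log Calabi-Yau pair which is not klt, we show that all the volume escapes to these centers. It does so along a self-similar profile on the essential skeleton, which we compute from filtrations of the section ring.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The minimal model program predicts that a projective variety which is not uniruled is birational to a minimal model, and the abundance conjecture predicts that the canonical divisor of this model is semi-ample. The natural setting for both statements is that of log canonical (lc) pairs \cite{KM,Kol}. In the analytic version of the program, due to Song-Tian \cite{ST1,ST2,ST3}, the \ka-Ricci flow should reach a minimal model after finitely many surgeries, and should then converge to a canonical metric on the canonical model. This paper concerns the second step.

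Let $(X,\Delta)$ be a projective lc pair of dimension $n$ with $K_X+\Delta$ semi-ample. Let $f:X\to Y$ be the fibration onto the canonical model, so that $K_X+\Delta\sim_{\mathbb Q}f^*A$ with $A$ ample, and put $\kappa=\dim Y$. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Ric(\omega)=-dd^c\log\omega^n$, and we usually omit pull-backs from the notation. Let $H$ be an ample $\mathbb Q$-divisor and let $\theta\in c_1(H)$ be a Fubini-Study form. The \ka-Ricci flow is
\begin{equation}\label{eq:krf}
\frac{\partial}{\partial t}\omega=-\Ric(\omega)+[\Delta],\qquad \omega(0)=\theta .
\end{equation}
The normalized flow is $e^{-s}\omega(e^s-1)$, so its limit is that of $\omega(t)/t$. A Fubini-Study form $\chi\in c_1(A)$ determines, up to a constant factor, an adapted measure $\mu$ on $X$ with $dd^c\log\mu=\chi-[\Delta]$. Then $\omega(t)=\theta+t\chi+dd^c\varphi$, where
\begin{equation}\label{eq:ma}
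(\theta+t\chi+dd^c\varphi)^n=e^{\dot\varphi}\mu,\qquad \varphi(0)=0 .
\end{equation}

When the singularities are at worst klt, the limit is known in each Kodaira dimension. If $\kappa=0$, then $\omega(t)$ converges to a Calabi-Yau metric, by Cao \cite{Cao} in the smooth case and Song-Yuan \cite{SY} in the singular case. If $\kappa=n$, the normalized flow converges to a \ka-Einstein current, by Tsuji \cite{Ts} and Tian-Zhang \cite{TZ}. If $0<\kappa<n$, Song-Tian \cite{ST1,ST2} proved that it converges to the twisted \ka-Einstein current on $Y$ defined by
\begin{equation}\label{eq:ST}
(\chi+dd^c\psi)^\kappa=e^{\psi}f_*\mu .
\end{equation}
These results were extended to singular varieties in \cite{EGZ1,GLZ}. For smooth $X$, smooth convergence away from the singular fibers and Gromov-Hausdorff convergence are now known as well \cite{HLT,LTZ}.

Much less is known for lc singularities. Berman-Guenancia \cite{BG} constructed \ka-Einstein currents when $K_X+\Delta$ is ample. Flows with cusps along a divisor were studied in \cite{LZ,CLS,DGL}. Chau-Ge-Li-Shen \cite{CGLS} constructed the flow on lc varieties, continued it through birational surgeries, and proved convergence when the canonical divisor is ample; see also \cite{GLZ}. In \cite[\S7]{CGLS} they ask for the long time behaviour on lc minimal models of arbitrary nonnegative Kodaira dimension.

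The klt theory does not suggest an answer. If the general fiber of $f$ is not klt, then $f_*\mu$ is identically infinite and \eqref{eq:ST} has no meaning. The fibers also have no Calabi-Yau metrics in the class of $H$, so the semi-flat forms used as barriers in \cite{ST2} do not exist.

To describe the limit, take a log resolution and consider the divisors along which $\mu$ has a pole of coefficient one. Let $d$ be the largest number of them that meet in a general fiber of $f$. Thus $d=0$ exactly when the general fiber is klt. Let $Z$ be a component of an intersection of $d$ such divisors which dominates $Y$, and let $n_Z$ be the number of components of its general fiber. We will see that
\begin{equation}\label{eq:muY}
\mu_Y:=n_Z^{-1}f_*\Res_Z\mu
\end{equation}
does not depend on $Z$. We will also see that
\begin{equation}\label{eq:can}
\omega_{can}^\kappa=e^\psi\mu_Y,\qquad \omega_{can}=\chi+dd^c\psi ,
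\end{equation}
has a unique solution whose singularities are milder than any logarithmic pole. On a Zariski open set it satisfies
$$\Ric(\omega_{can})=-\omega_{can}+\omega_{WP},$$
where $\omega_{WP}=\chi-dd^c\log\mu_Y$ is the Weil-Petersson form of the family $Z\to Y$. Our first result is the following.

\begin{theorem}\label{thm-main1}
Let $(X,\Delta)$ be a projective lc pair with $K_X+\Delta$ semi-ample, and let $\omega(t)$ be the maximal weak solution of \eqref{eq:krf}. There is a constant $c$ such that the following hold as $t\to\infty$.
\begin{enumerate}
\item We have
$$\frac{\varphi(t)}{t}-(\kappa-d)\log t\longrightarrow f^*\psi+c\qquad\text{in }L^1(X).$$
In particular, the normalized flow converges in the sense of currents to $f^*\omega_{can}$, which depends only on $(X,\Delta)$.
\item The densities $t^{d-\kappa}\omega(t)^n/\mu$ are uniformly bounded for $t\geq1$, and they converge to $e^{f^*\psi+c+\kappa-d}$ in $L^p(X)$ for every $p<\infty$.
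\end{enumerate}
\end{theorem}

\begin{remark}
The maximal weak solution is defined in Definition \ref{def-flow}. The $L^p$ spaces refer to a smooth volume form on a resolution. Part (1) also holds for the unbounded initial potentials of \cite{CGLS}; see Remark \ref{rk-initial}.
\end{remark}

Now suppose that $K_X+\Delta\sim_{\mathbb Q}0$ and $d>0$. The total volume of $\omega(t)$ is constant, but by Theorem \ref{thm-main1} the volume form decays like $t^{-d}$ on the klt locus. Our second result says where the volume goes.

Attach to each $Z$ as above an open orthant $S_Z=(0,\infty)^d$, and put $S=\bigsqcup S_Z$. These are the top dimensional cones of the essential skeleton. If $s_1,\dots,s_d$ define the divisors through $Z$, we set, near $Z$,
$$\Log_t=-t^{-1}(\log|s_1|^2,\dots,\log|s_d|^2)\in S_Z .$$
Each $v\in S$ is a monomial valuation. A bounded function $g$ on $S$ therefore defines a filtration of the section ring of $H$, and its volume, by
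\begin{equation}\label{eq:V}
\lambda_g(s)=\inf_{v\in S}\big(v(s)+kg(v)\big),\qquad
\V(g)=\lim_{k\to\infty}\frac{1}{kN_k}\max\sum_{j=1}^{N_k}\lambda_g(s_j).
\end{equation}
Here $s\in H^0(kH)$, the maximum is over bases $(s_j)$ of $H^0(kH)$, and $k$ is sufficiently divisible.

\begin{theorem}\label{thm-main2}
Suppose that in Theorem \ref{thm-main1} we have $K_X+\Delta\sim_{\mathbb Q}0$ and $d>0$. Choose the resolution as in Assumption \ref{mainass}, and scale $\mu$ so that $\Res_Z\mu$ has mass one. There is a function $g$ on $S$, convex and non-increasing on each orthant and with $\sup g=c$, which has the following properties.
\begin{enumerate}
\item For every compact $B\subset S$,
$$\frac{\varphi(t)}{t}+d\log t-g\circ\Log_t\longrightarrow0$$
in measure on $\Log_t^{-1}(B)$, with respect to $t^{-d}\mu$.
\item The measures $(\Log_t)_*\omega(t)^n$ converge weakly to
$$e^{\,g-v\cdot\nabla g-d}\,dv ,$$
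and this measure has the full mass $H^n$.
\item The function $g$ is determined by $\V$. Namely, fix $\e>0$ and $h=1/N$, put $g_0=0$, and let $g_j$ be the unique maximizer of
$$u\longmapsto\V(u)-\frac{h}{H^n}\int_Se^{(u-g_{j-1})/h-\e\ell}\,dv$$
among bounded continuous functions. Here $\ell$ is the positive function, linear on each orthant, defined in \S\ref{sec-skeleton}. Then $g=\lim_{\e\to0}\lim_{N\to\infty}g_N$.
\end{enumerate}
\end{theorem}

The functional $\V$ plays the role of the non-Archimedean \MA\ energy \cite{BJ2}. So (3) is the implicit Euler scheme for a non-Archimedean \ka-Ricci flow, and $g$ should be viewed as an expanding soliton of that flow. The simplest picture is $X=\mathbb P^1$ with $\Delta=\{0\}+\{\infty\}$. With $x=\log|z|^2$ and $\vartheta=\arg z$, the flow equation has the explicit self-similar solution
$$\frac{2t}{x^2+4\pi^2t^2}\,dx\wedge\frac{d\vartheta}{2\pi},$$
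whose area follows a Cauchy distribution in the variable $x/t$.

We now outline the proofs. The two theorems have to be proved together, because the equation for $\psi$ comes from the region where the volume lies, and this region leaves every compact subset of the klt locus. After rescaling time by $T$, we compare the flow with klt flows whose cone angles along the horizontal divisors are of order $1/T$. We then replace these flows by finitely many elliptic equations. Both errors are small uniformly in $T$. Finally we find the limit of each elliptic equation as $T\to\infty$ by a variational argument. Its main point is a sharp upper bound for the \MA\ energy of the total space in terms of $\V$. We obtain it by restricting a geodesic of the total space to the fibers.

Several ingredients come from earlier work. Time discretization goes back to Crandall-Liggett \cite{CL}, and to Rubinstein \cite{Ru} for the \ka-Ricci flow. Semi-concavity and mollification in time are used as in \cite{GLZ}. Limits of volume forms on skeleta were studied by Boucksom-Jonsson \cite{BJ1}, and limits of Calabi-Yau potentials in degenerating families by Li \cite{Li1,Li2}. The comparison of Archimedean and non-Archimedean energies follows the philosophy of \cite{BBJ}, and we use Berndtsson's convexity theorem in the same way as Zhang \cite{Zh}.

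In section 2 we fix notation and define the flow and the current $\omega_{can}$. Section 3 contains the uniform estimates, and section 4 the limit of the discretized equation. Theorems \ref{thm-main1} and \ref{thm-main2} are proved in sections 5 and 6.

\section{Preliminaries}

\subsection{Divisors and residues}

Put $r=n-\kappa$. Let $\pi:X'\to X$ be a log resolution, and write
$$K_{X'}+\sum m_EE=\pi^*(K_X+\Delta),\qquad m_E\leq1 .$$
Then $\mu=\prod|s_E|^{-2m_E}dV$ for a smooth volume form $dV$, where $s_E$ defines $E$ and $|s_E|<1$. Let $D_1,D_2,\dots$ be the divisors with $m_E=1$ that dominate $Y$.

A \emph{stratum} is a connected component of an intersection of some of the $D_i$, and $X'$ itself counts as one. A stratum is \emph{minimal} if it dominates $Y$ and has codimension $d$. Near a minimal stratum $Z=\{z_1=\dots=z_d=0\}$ we write
$$\mu=\prod_{i=1}^d\frac{\sqrt{-1}\,dz_i\wedge d\bar z_i}{2\pi|z_i|^2}\wedge\mu',\qquad \Res_Z\mu:=\mu'|_Z .$$
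The same formula defines residues on a general fiber $F=X'_y$, on which $\mu$ induces a measure up to a constant factor.

\begin{lemma}\label{lem-residue}
On a general fiber $F$, all strata of codimension $d$ have the same finite residue mass.
\end{lemma}

\begin{proof}
The masses are finite, because no further divisor of coefficient one meets such a stratum. Let $W$ be a dlt modification of the log Calabi-Yau pair $(X_y,\Delta_y)$. A quasi-monomial valuation of log discrepancy zero is monomial at the generic point of a stratum, both on $F$ and on $W$. Comparing rational ranks, we see that the largest codimension of a stratum of $W$ is also $d$.

Let $v$ be a monomial valuation with rationally independent weights at a codimension $d$ stratum of $F$. Its center on $W$ is a stratum of codimension $d$, and both strata have the residue field of $v$ as their function field. The values of the two systems of local equations are bases of the value group of $v$. On initial forms, the two systems therefore differ by an element of $GL_d(\mathbb Z)$ and by factors from the residue field. Hence the two Poincar\'e residues agree up to sign.

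Finally, any two minimal lc centers of $W$ are $\mathbb P^1$-linked \cite[Theorem 4.40]{Kol}. The residues at the two sections of a $\mathbb P^1$-link agree up to sign, which proves the lemma.
\end{proof}

Thus \eqref{eq:muY} does not depend on $Z$. Over a Zariski open subset of $Y$ we have $\mu=\mu_y\otimes\mu_Y$, where the fiber measure $\mu_y$ has residue mass one on each stratum of codimension $d$. We make the following choices once and for all.

\begin{assumption}\label{mainass}
\leavevmode
\begin{enumerate}
\item $a=\frac1{2k}\log|s_a|^2\leq0$, where $s_a$ is a section of $kH$ vanishing on every $D_i$. Thus $a$ is $\frac12\theta$-PSH.
\item $b=\frac1k\log|s_b|^2\leq0$, where $s_b$ is a section of $kA$, and the set $Y^\circ=\{b>-\infty\}$ is smooth. If $\kappa=0$ we take $b=0$.
\item The union $G$ of the divisors $E$ and the poles of $a$ and $b$ has simple normal crossings. Over $Y^\circ$, the map $f:X'\to Y$ is smooth and $G$ has relative simple normal crossings.
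\item Every stratum dominates $Y$.
\end{enumerate}
\end{assumption}

To arrange this, choose $a$ and resolve its poles. Then choose $b$ and blow up over $Y\setminus Y^\circ$. For (4), blow up the strata that do not dominate $Y$. Each such blow-up reduces their number.

\subsection{PSH functions}

We call a measure \emph{klt} if on some log resolution it has the form $\prod|s_E|^{-2m'_E}dV'$, with $dV'$ a smooth volume form and all $m'_E<1$. Let $\beta$ be a smooth closed semi-positive form on an $n$-dimensional projective manifold, with $V=\int\beta^n>0$. Put $\ma(u)=V^{-1}(\beta+dd^cu)^n$. Let $\nu$ be a measure whose density is positive almost everywhere and lies in $L^p$ for some $p>1$. We use the following known facts.

\smallskip
(P1) If $h>0$ and $w$ is bounded, then $\ma(u)=e^{(u-w)/h}\nu$ has a bounded $\beta$-PSH solution. If $\nu$ has mass one, so does $\ma(u)=\nu$, and this solution is smooth on a Zariski open set when $\nu$ is klt \cite{EGZ,BEGZ}. Its oscillation is bounded in terms of $n$ and
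$$\sup\Big\{\int|u'|^{n+1}d\nu:\ u'\in PSH(\beta),\ \sup u'=0\Big\}$$
only \cite[Theorem A]{GL}.

\smallskip
(P2) If $u,u'$ are bounded and $\beta$-PSH, with $\ma(u)\geq e^{(u-w)/h}\nu$ and $\ma(u')\leq e^{(u'-w')/h}\nu$, then $u-u'\leq\sup(w-w')$. This follows from the comparison principle.

\smallskip
(P3) The \MA\ energy is defined on bounded $\beta$-PSH functions, up to a constant, by
$$E(u')-E(u)=\frac1{(n+1)V}\sum_{i=0}^n\int(u'-u)(\beta+dd^cu')^i\wedge(\beta+dd^cu)^{n-i}.$$
It satisfies $E(u')-E(u)\leq\int(u'-u)\ma(u)$ \cite{BEGZ}. Any bounded $\beta$-PSH functions $u_0,u_1$ are joined by a weak geodesic $u_\rho$, $0\leq\rho\leq1$. The function $u_{\operatorname{Re}\zeta}(x)$ is $\beta$-PSH in $(x,\zeta)$, the path is Lipschitz in $\rho$ with constant $\sup|u_1-u_0|$, and $E(u_\rho)$ is affine in $\rho$ \cite[\S3]{DDL}.

\smallskip
We can now define the canonical current. For $\e>0$ the measure $e^{\e b}\Res_Z\mu$ is klt on $Z$. By \cite[Proposition 3.2]{ST2} and H\"older's inequality, $e^{\e b}\mu_Y$ has an $L^p$ density on a resolution of $Y$, for some $p>1$. So there is a bounded $\chi$-PSH function $\psi_\e$ with
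\begin{equation}\label{eq:psie}
\chi_\e^\kappa=e^{\psi_\e+\e b}\mu_Y,\qquad \chi_\e:=\chi+dd^c\psi_\e .
\end{equation}

\begin{lemma}\label{lem-can}
There is a unique $\chi$-PSH function $\psi$ which solves \eqref{eq:can} on $Y^\circ$ and satisfies $\psi\geq\de b-C_\de$ for every $\de>0$. It is the decreasing limit of $\psi_\e$ as $\e\to0$.
\end{lemma}

\begin{proof}
By (P2), $\psi_\e$ decreases as $\e\to0$. For large $C$ the function $\underline\psi=\frac14\psi_{1/4}+\frac34b-C$ satisfies $(\chi+dd^c\underline\psi)^\kappa\geq e^{\underline\psi-b/2}\mu_Y$ on $Y^\circ$. Let $\e\leq1/4$. By the mixed \MA\ inequality \cite{Di}, the function $w=(1-2\e)\psi_\e+2\e\underline\psi$ satisfies $(\chi+dd^cw)^\kappa\geq e^w\mu_Y$.

Since $w\leq\frac32\e b+C$, the comparison principle on relatively compact subsets of $Y^\circ$ puts $w$ below every $\psi_{\e'}$. It also puts $w$ below every solution $\psi'$ as in the statement. Hence $\psi_\e$ converges locally uniformly on $Y^\circ$ to such a solution $\psi$, and $\psi\leq\psi'$. Conversely, (P2) applied to $\max(\psi',\psi_\e)$ gives $\psi'\leq\psi_\e$.
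\end{proof}

\subsection{Weak solutions}

Let $\nu$ be a klt measure. By \cite{ST3,GLZ}, equation \eqref{eq:ma} with $\mu$ replaced by $\nu$ has a solution $\varphi^\nu$ for all time. It is bounded on bounded time intervals, smooth on a Zariski open set for $t>0$, and tends to $0$ uniformly as $t\to0$. It is a limit of solutions with smooth nondegenerate data. For these, $q=\ddot\varphi=\operatorname{tr}_\omega\dot\omega$ satisfies $\dot q=\Delta_\omega q-|\dot\omega|^2\leq\Delta_\omega q-q^2/n$. Therefore
\begin{equation}\label{eq:concave}
\ddot\varphi^{\,\nu}\leq n/t .
\end{equation}

\begin{lemma}\label{lem-comp}
Let $w$ be smooth and bounded above on $\Omega\times(0,t_1)$, where $\Omega$ is Zariski open. Suppose that $\limsup_{t\to0}\sup w(t)\leq0$, that $\theta+t\chi+dd^cw>0$, and that $(\theta+t\chi+dd^cw)^n\geq e^{\dot w}\nu$. Then $w\leq\varphi^\nu$. In particular, $\varphi^\nu$ decreases when $\nu$ increases.
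\end{lemma}

\begin{proof}
Shrink $\Omega$ so that $\varphi^\nu$ is smooth there, and so that some $\theta$-PSH function $a'\leq0$ is smooth on $\Omega$ and tends to $-\infty$ at its boundary. For $0<\alpha<1$ the function
$$w_\alpha=\alpha w(t/\alpha)+(1-\alpha)(a'-t)+nt\log\alpha$$
is a strict subsolution which tends to $-\infty$ at the boundary of $\Omega$. The maximum principle gives $w_\alpha\leq\varphi^\nu$. Now let $\alpha\to1$.
\end{proof}

\begin{definition}\label{def-flow}
The \emph{maximal weak solution} of \eqref{eq:ma} is
$$\varphi=\inf\{\varphi^\nu:\ \nu\text{ is klt and }\nu\leq\mu\}.$$
\end{definition}

Proposition \ref{prop-sandwich} shows that $\varphi$ is a decreasing limit of klt flows and is locally bounded off $G$. By $\omega(t)^n$ we mean the Bedford-Taylor measure on $X'\setminus G$. For $\Delta=0$ we recover the solution of \cite{CGLS}. Indeed, that solution is also a decreasing limit of klt flows \cite[\S4.4]{CGLS}, and it lies below every $\varphi^\nu$ by Lemma \ref{lem-comp}.

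\section{A rescaled parabolic \MA\ equation}

\subsection{An approximate equation}

For $T\geq1$, $0\leq\tau\leq2$ and $0<\e\leq1/4$, put
$$\beta_\tau=T^{-1}\theta+\tau\chi,\qquad \xi=T^{-1}a+b,\qquad \sigma_T=T^{-d}e^{\e\xi}\mu .$$
We also write $\beta=\frac12\beta_2$. Then $\xi$ is $\beta$-PSH, $\beta_\tau\geq\tau\beta$, and $\int\beta^n$ is comparable to $T^{-r}$. We rescale the flow by
\begin{equation}\label{eq:rescale}
\Phi_T(\tau)=T^{-1}\varphi(T\tau)-(\kappa-d)\tau\log T .
\end{equation}
The measure $e^{\e\xi}\mu$ is klt. Let $\varphi^\e_T$ be its flow, and define $\Phi^\e_T$ from $\varphi_T^\e$ by the same formula. Then
\begin{equation}\label{eq:app}
(\beta_\tau+dd^c\Phi^\e_T)^n=T^{-r}e^{\dot\Phi^\e_T}\sigma_T,\qquad \Phi^\e_T(0)=0,\qquad \ddot\Phi^\e_T\leq n/\tau .
\end{equation}
Constants never depend on $T$. They may depend on $\e$ unless we say otherwise.

\subsection{A priori estimates}

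When $d>0$, the densities of $\sigma_T$ are not bounded in any $L^p$ with $p>1$. The next lemma is a substitute. It holds because $\beta_2$ has size $1/T$ along the fibers.

\begin{lemma}\label{lem-moment}
We have $C^{-1}\leq\sigma_T(X')\leq C$. For every $q\geq1$ there is a constant $C_q$ such that $\int|\Phi|^qd\sigma_T\leq C_q$ for all $\beta_2$-PSH functions $\Phi$ with $\sup\Phi=0$.
\end{lemma}

\begin{proof}
The lower bound on the mass is read off near a general point of a minimal stratum. For the upper bounds we work near an arbitrary point of $X'$. Choose coordinates $(z',z'')\in\mathbb D^e\times B$ in which $G$ is a union of coordinate hyperplanes and the $D_i$ through the point are $\{z_i'=0\}$. Assumption \ref{mainass}(4) gives $e\leq d$. Hence, for some $c_0>0$,
$$\sigma_T\leq C\,\eta_T\otimes Q(z'')dV(z''),\qquad \eta_T=T^{-e}\prod_{i=1}^e|z'_i|^{-2+c_0/T}dV(z').$$
Here $Q\in L^p$ for some $p>1$, and the mass of $\eta_T$ is bounded.

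Put $m(z')=\sup_{z''\in\frac12B}\Phi(z',z'')$. Since $\beta_2$ is bounded above by a fixed form, local compactness of negative PSH functions gives
$$\int_{\frac14B}|\Phi(z',\cdot)|^qQ\,dV\leq C_q(1+|m(z')|)^q .$$
It remains to bound the moments of $m$ with respect to $\eta_T$.

The stratum $\{z'=0\}$ dominates $Y$. So, after shrinking $\mathbb D^e$, the set $\mathbb D^e\times\frac12B$ contains a coordinate box $\mathbb D^e\times U\times B'$ with coordinates $(z',y,z''')$, where $y=f(z)$ and $U\Subset Y^\circ$. By compactness of normalized quasi-PSH functions, there is $y\in U$ with $\sup_{X'_y}\Phi\geq-C$.

The function $\phi=T(\Phi-\sup_{X'_y}\Phi)$ is $\theta$-PSH on $X'_y$. Skoda's estimate \cite{Ze} is uniform on the smooth fibers over $U$. So $m'(z')=\sup_{z'''}\phi(z',y,z''')$ satisfies $\int e^{-\alpha m'}dV(z')\leq C$ for a fixed $\alpha>0$. Apply H\"older's inequality with exponents $1/\de$ and $1/(1-\de)$, where $\de=c_1/T$ and $c_1$ is small compared with $c_0$. This gives
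$$\int e^{-\de\alpha m'}d\eta_T\leq C\Big(T^{-e}\int\prod|z_i'|^{-2+c_0/(2T)}dV(z')\Big)^{1-\de}\leq C .$$
Since $m\geq m'/T-C$, we get $\int e^{-c_1\alpha m}d\eta_T\leq C$, and the lemma follows.
\end{proof}

By (P1) and Lemma \ref{lem-moment}, there are $\beta$-PSH functions $U^\e_T$, smooth on a Zariski open set, with
\begin{equation}\label{eq:U}
|U^\e_T|\leq C,\qquad(\beta+dd^cU^\e_T)^n\geq C^{-1}T^{-r}\sigma_T .
\end{equation}

\begin{lemma}\label{lem-C0}
For $0<\tau\leq2$ we have $-C\tau(1+|\log\tau|)\leq\Phi^\e_T(\tau)\leq C$. For $1/T\leq\tau\leq1$ we also have $\Phi^\e_T(\tau)\leq C\tau(1+|\log\tau|)$.
\end{lemma}

\begin{proof}
For large $C$, the function $\tau U^\e_T+n\tau\log\tau-C\tau$ is a subsolution of \eqref{eq:app}. Lemma \ref{lem-comp} then gives the lower bound.

Equation \eqref{eq:app} gives $\int e^{\dot\Phi^\e_T}d\sigma_T\leq C$. By Jensen's inequality in time, $\int e^{\Phi^\e_T(\tau)/\tau}d\sigma_T\leq C$. Hence $\int\Phi^\e_T\,d\sigma_T\leq C$, and Lemma \ref{lem-moment} gives $\Phi^\e_T\leq C$.

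Finally, the measure $e^{\e\xi}\mu$ increases with $T$. For $1\leq t\leq T$ we therefore have $\varphi^\e_T(t)\leq\varphi^\e_t(t)\leq t(C+(\kappa-d)\log t)$. The last claim follows by taking $t=T\tau$.
\end{proof}

\begin{proposition}\label{prop-sandwich}
There is a constant $C$, independent of both $T$ and $\e$, such that for $0\leq\tau<2$
$$\Phi^\e_T+3\e(\xi-C)\leq\Phi_T\leq\Phi^\e_T\leq C .$$
\end{proposition}

\begin{proof}
We have $\Phi_T\leq\Phi^\e_T\leq\Phi^{1/4}_T\leq C$. For the first inequality, put
$$\underline\Phi=\tau\big(\tfrac14U^{1/4}_T+\tfrac34\xi\big)+n\tau\log\tau-C\tau .$$
By \eqref{eq:U}, for large $C$,
$$(\beta_\tau+dd^c\underline\Phi)^n\geq T^{-r-d}e^{\dot{\underline\Phi}-\xi/2}\mu .$$
By concavity of $\log\det$, the function $w=(1-2\e)\Phi^\e_T+2\e\underline\Phi$ satisfies
$$(\beta_\tau+dd^cw)^n\geq T^{-r-d}e^{\dot w-2\e^2\xi}\mu\geq T^{-r-d}e^{\dot w}\mu .$$
After undoing the rescaling, $w$ is a subsolution for every klt measure $\nu\leq\mu$. So $w\leq\Phi_T$ by Lemma \ref{lem-comp}. Since $\Phi_T^\e\leq C$ and $\underline\Phi\geq\frac32\xi-C$, the proposition follows.
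\end{proof}

\subsection{Discretization in time}

Let $h=1/N$ and $\tau_j=jh$. Put $\Phi_0=0$. Using (P1), define bounded functions $\Phi_j=\Phi_{j,T}$ for $1\leq j\leq N$ by
\begin{equation}\label{eq:scheme}
(\beta_{\tau_j}+dd^c\Phi_j)^n=T^{-r}e^{(\Phi_j-\Phi_{j-1})/h}\sigma_T .
\end{equation}

\begin{proposition}\label{prop-scheme}
We have $|\Phi_j|\leq C$. If $T\geq N$, then
$$\sup|\Phi^\e_T(1)-\Phi_N|\leq CN^{-1/4}.$$
The constants do not depend on $N$.
\end{proposition}

\begin{proof}
Write $\Phi=\Phi^\e_T$. The functions $\tau_jU^\e_T+nh\sum_{i\leq j}\log\tau_i-C\tau_j$ form a subsolution of \eqref{eq:scheme}. So (P2) gives
\begin{equation}\label{eq:schemelow}
\Phi_j\geq-C\tau_j(1+|\log\tau_j|).
\end{equation}
From $\ddot\Phi\leq n/\tau$ we get
\begin{equation}\label{eq:super}
\dot\Phi(\tau_j)-\frac{\Phi(\tau_j)-\Phi(\tau_{j-1})}h\leq\frac nh\int_{\tau_{j-1}}^{\tau_j}\log\frac{\tau_j}\tau\,d\tau\leq\frac nj .
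\end{equation}
By (P2) and induction, $\Phi_j\leq\Phi(\tau_j)+nh(1+\log N)$. This proves the first claim and one half of the second.

For the other half we may assume that $N$ is large. Put $\de=h^{1/3}$, and let $w$ be the convolution of $\Phi$ in $\tau$ with an even mollifier supported in $[-\de,\de]$. Since $\beta_\tau$ is affine in $\tau$ and $\log\det$ is concave, for $2\de\leq\tau\leq1$ we have
$$(\beta_\tau+dd^cw)^n\geq T^{-r}e^{\dot w}\sigma_T,\qquad|\ddot w|\leq C\de^{-2}.$$
By (P2), as long as $\tau_{j-1}\geq2\de$,
$$\sup(w(\tau_j)-\Phi_j)\leq\sup(w(\tau_{j-1})-\Phi_{j-1})+Ch^2\de^{-2}.$$
Start from an index with $\tau_j\in[2\de,3\de]$. There $w(\tau_j)-\Phi_j\leq C\de|\log\de|$, by Lemma \ref{lem-C0} and \eqref{eq:schemelow}. It follows that
$$w(1)-\Phi_N\leq C(\de|\log\de|+h\de^{-2}).$$
Finally, $\Phi$ is bounded and semi-concave on $[\frac14,2]$, so it is uniformly Lipschitz on $[\frac12,\frac32]$. Hence $|w(1)-\Phi(1)|\leq C\de$.
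\end{proof}

\section{The limit of the discretized equation}

In this section $\e$ and $N$ are fixed, and $T\to\infty$ along an arbitrary sequence.

We may assume that the minimal strata have connected fibers over $Y^\circ$. Indeed, this holds after base change by a finite cover of $Y$, and we can choose $b$ so that the cover is \'etale over $Y^\circ$. Resolve the main component of the fiber product, without changing it over $Y^\circ$, and pull back $\theta,\chi,\mu,a,b$. The coefficients $m_E$ remain at most one \cite[Proposition 5.20]{KM}, and Assumption \ref{mainass} is restored by blowing up over the complement of $Y^\circ$. The general fibers do not change, and the results of section 3 apply to the new data. By uniqueness, $\psi_\e$ and $\Phi^\e_T$ pull back to the corresponding functions. So their convergence in $L^1$ can be checked on the cover. No cover is needed when $\kappa=0$.

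\subsection{The skeleton}\label{sec-skeleton}

Define $S=\bigsqcup S_Z$ and $\Log_T$ as in the introduction, using disjoint neighbourhoods of the minimal strata. Outside these neighbourhoods we set $g\circ\Log_T=0$. If $d=0$, then $S$ is a single point of mass one, which stands for the trivial valuation.

If $s=\sum_\alpha s_\alpha(z'')z'^\alpha$ near $Z=\{z'=0\}$ and $v\in S_Z$, then $v(s)=\min\{\alpha\cdot v:s_\alpha\not\equiv0\}$. We put $\ell(v)=v(s_a)/(2k)$, with $s_a$ and $k$ as in Assumption \ref{mainass}. This function is linear with positive coefficients on each orthant.

Fix $y\in Y^\circ$, and put $F=X'_y$ and $\sigma_{T,y}=T^{-d}e^{\e a/T}\mu_y$. Cover each $Z_y$ by finitely many charts $(z',z'')$ of $F$ adapted to $G$, and choose a subordinate partition of unity on $Z_y$. Let $\zeta\in S_Z$ have large entries. In each chart consider the product measure
$$\prod_{i=1}^d\frac{\sqrt{-1}\,dz'_i\wedge d\bar z'_i}{2\pi|z'_i|^2}\otimes\Res\mu_y\quad\text{on the set}\quad\{\zeta_i\leq-\log|z_i'|^2\leq\zeta_i+1\ \text{for all }i\}.$$
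Summing these with the partition of unity, we obtain a probability measure $\gamma_\zeta$ on $F$.

\begin{lemma}\label{lem-cell}
\leavevmode
\begin{enumerate}
\item We have $\gamma_\zeta\leq C\mu_y$, and $\Log_T=v+O(1/T)$ on the support of $\gamma_{Tv}$. Moreover $\sigma_{T,y}-\int e^{-\e\ell(v)}\gamma_{Tv}\,dv\to0$ in total variation, where the integral is over those $v$ for which $\gamma_{Tv}$ is defined.
\item If $\phi$ is $\theta$-PSH on $F$, then $\zeta\mapsto\int\phi\,d\gamma_\zeta$ differs from a convex function by at most $C$, and
$$0\leq\sup_F\phi-\int\phi\,d\gamma_\zeta\leq C(1+|\zeta|).$$
\item Let $s$ be a nonzero section of a Hermitian line bundle on $F$. Then $\int|T^{-1}\log|s|^2+v(s)|\,d\gamma_{Tv}\to0$. If sections $s_T$ converge to $s$, then
$$\liminf T^{-1}\int\log|s_T|^2d\gamma_{Tv}\geq-v(s).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In each chart, $\mu_y$ is the above product measure times a continuous factor equal to $1$ on $Z_y$. Also $a/T+\ell\circ\Log_T\to0$ in measure. This gives the claim on $\Log_T^{-1}(B)$ for every compact $B\subset S$. A chart meeting only $e<d$ of the $D_i$ has mass $O(T^{e-d})$. Near $Z_y$, the region where some $v_i\leq\de$ has mass $O(\de)$, and the mass decays exponentially for large $v$.

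(2) Torus averages of a PSH function are convex in the logarithms of the radii, and the local potentials of $\theta$ are bounded. Next, $\gamma_\zeta\leq Ce^{C|\zeta|}Q\,dV$ with $Q\in L^p$ for some $p>1$. By Skoda's estimate, $\int e^{\alpha(\sup\phi-\phi)}d\gamma_\zeta\leq Ce^{C|\zeta|}$ for some $\alpha>0$. Now apply Jensen's inequality.

(3) We compute in local trivializations, which changes $\log|s|^2$ by a bounded amount. The functions $e^{Tv(s)/2}s(e^{-Tv/2}z',z'')$ converge locally uniformly to the initial form of $s$. This form is nonzero in every chart, because $Z_y$ is connected. So the logarithms converge in every $L^q_{loc}$, which gives the first claim.

For the second claim, let $I_T(t)$ and $I(t)$ be the integrals of $\log|s_T|^2$ and $\log|s|^2$ against $\gamma_{tv}$. These are convex in $t$, and $I_T\to I$ pointwise. We have just seen that $I(t)=-tv(s)+O(1)$. For fixed large $t_0$, convexity gives
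$$\liminf\frac{I_T(T)}{T}\geq\frac{I(2t_0)-I(t_0)}{t_0}.$$
Let $t_0\to\infty$.
\end{proof}

Put $V_F=\int_F\theta^r$ and $V_Y=\int_Y\chi^\kappa$, and let $\varpi=\chi_\e^\kappa/V_Y$, a probability measure on $Y^\circ$. By \eqref{eq:psie},
\begin{equation}\label{eq:P}
P_T:=V_Y^{-1}e^{\psi_\e}\sigma_T=\sigma_{T,y}\otimes\varpi .
\end{equation}
We say that a uniformly bounded family of functions $u_T$ on $X'$ has \emph{profile} $g$, where $g$ is bounded and continuous on $S$, if
$$\int|u_T-g\circ\Log_T|\,dP_T\to0 .$$
Lemma \ref{lem-moment} gives $\int|b|\,dP_T\leq C$, so no mass escapes from $Y^\circ$. The masses of $\sigma_{T,y}$ are bounded locally uniformly in $y$. Hence a profile can be checked on almost every fiber, and $\int g\circ\Log_T\,dP_T\to\int_Sg\,e^{-\e\ell}dv$.

\subsection{Filtrations}

For $g$ bounded on $S$, formula \eqref{eq:V} defines a multiplicative filtration of $\bigoplus H^0(F,kH)$, with $k\inf g\leq\lambda_g\leq k\sup g$. The maximum in \eqref{eq:V} is attained by any basis $(s_j)$ adapted to the filtration, that is, one for which $\lambda_g(\sum c_js_j)=\min_{c_j\neq0}\lambda_g(s_j)$. The limit exists by \cite{BC}.

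Let $E_F$ be the energy on $(F,\theta)$ with $E_F(0)=0$. For adapted bases $(s_j)$ of $H^0(F,kH)$ we will use the formula
\begin{equation}\label{eq:slope}
\V(g)=\lim_{k\to\infty}\lim_{T\to\infty}\frac1TE_F\Big(\frac1k\log\sum_j|s_j|^2e^{T\lambda_g(s_j)}\Big).
\end{equation}
This combines two known results. Rounding the weights to integers changes the inner limit by at most $1/k$. For integer weights, the inner limit is the volume of the filtration generated in degree $k$, by the slope formula for test configurations \cite{PS,BHJ}. These volumes converge to $\V(g)$ by Fujita approximation for filtered linear series \cite[\S1]{BC}.

The subspace $\{\lambda_g\geq x\}$ of $H^0(F,kH)$ is cut out by monomial ideals along the $Z_y$, and finitely many of these suffice. There are only countably many finite collections of monomial ideals. So generic base change applies to all of them, and to all $k$, when $y$ lies outside a countable union of proper subvarieties. We call such $y$ \emph{very general}. For very general $y$, and for all $g$ at once, the subspaces of the filtration have the same dimensions as on the generic fiber over $\mathbb C(Y)$. In particular $\V(g)$ does not depend on the very general point $y$.

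\subsection{Upper and lower bounds on the energy}

Fix $\tau\in(0,1]$. Let $E_T$ and $\ma_T$ be the energy and the normalized \MA\ operator of $\beta_\tau$, with $E_T(\tau\psi_\e)=0$. We have
\begin{equation}\label{eq:vol}
\int\beta_\tau^n=\binom nr\tau^\kappa T^{-r}V_FV_Y\,(1+O(1/T)).
\end{equation}
Expanding $(T^{-1}\theta+\tau\chi_\e)^n$ shows that
\begin{equation}\label{eq:TV}
\ma_T(\tau\psi_\e)\longrightarrow V_F^{-1}\theta^r|_{X'_y}\otimes\varpi\qquad\text{in total variation.}
\end{equation}

\begin{lemma}\label{lem-upper}
Let $\Psi_T$ be uniformly bounded $\beta_\tau$-PSH functions, and put $u_T=\Psi_T-\tau\psi_\e$. There are uniformly bounded Borel functions $e_T$ on $Y^\circ$ such that
$$E_T(\Psi_T)\leq\int e_T\,d\varpi+o(1),$$
and which have the following property. If $y$ is very general and $\int u_T\,d\gamma_{Tv}\to g(v)$ on $S$ along a subsequence, then $\limsup e_T(y)\leq\V(g)$ along this subsequence.
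\end{lemma}

\begin{proof}
Let $\Psi_{T,\rho}$ be the geodesic from $\tau\psi_\e$ to $\Psi_T$. Let $w_T$ be its right derivative at $\rho=0$, which is uniformly bounded. By (P3),
$$E_T(\Psi_T)=\frac{E_T(\Psi_{T,\rho})}{\rho}\leq\int\frac{\Psi_{T,\rho}-\tau\psi_\e}{\rho}\,\ma_T(\tau\psi_\e).$$
Let $\rho\to0$ and use \eqref{eq:TV}. This gives the first claim, with $e_T(y)=V_F^{-1}\int_{X'_y}w_T\,\theta^r$.

Now fix a very general $y$. A bounded $\theta$-PSH function $\phi$ on $F$ defines a norm
$$\|s\|_\phi^2=\int_F|s|^2e^{-k\phi}$$
on $H^0(F,K_F+kH)$. Let $N'_k$ be the dimension of this space, and put
$$\mathcal L_k(\phi)=-\frac1{kN'_k}\log\det\big(\|\cdot\|_\phi^2/\|\cdot\|_0^2\big).$$
The restriction of $T(\Psi_{T,\rho}-\tau\psi_\e(y))$ to $F$ is a subgeodesic from $0$ to $Tu_T$. By Berndtsson's theorem on the positivity of direct images \cite{Be,PT}, $\mathcal L_k$ is convex along it. Differentiating at $\rho=0$, we get
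$$T^{-1}\mathcal L_k(Tu_T)\geq\int_Fw_T\,B_k ,$$
where $B_k$ is the Bergman probability measure of $\|\cdot\|_0$.

The densities of $B_k$ are uniformly bounded, and $\limsup B_k\leq\theta^r/V_F$ pointwise by the local Morse inequality \cite{Bm}. Both sides have mass one, so $B_k\to\theta^r/V_F$ in total variation. Thus
\begin{equation}\label{eq:quant}
e_T(y)\leq T^{-1}\mathcal L_k(Tu_T)+\de_k ,
\end{equation}
where $\de_k\to0$ and $\de_k$ does not depend on $T$.

Fix $k$. Choose a basis $s_{j,T}$ which is orthonormal for $\|\cdot\|_0$ and orthogonal for $\|\cdot\|_{Tu_T}$, and write $\|s_{j,T}\|^2_{Tu_T}=e^{-Tx_{j,T}}$. Then
$$T^{-1}\mathcal L_k(Tu_T)=\frac1{kN'_k}\sum_jx_{j,T}.$$
The numbers $x_{j,T}$ are bounded. After passing to a further subsequence, $x_{j,T}\to x_j$, and the $s_{j,T}$ converge to a basis $(s_j)$.

Since $H|_F$ is big, for some $k_0$ there is a nonzero section $s_0$ of $k_0H-K_F$ vanishing on $G\cap F$. Then $|s_0|^2\mu_y$ has bounded density. For every $v\in S$, Lemma \ref{lem-cell}(1) and Jensen's inequality give
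$$-Tx_{j,T}\geq\int\log|s_0s_{j,T}|^2d\gamma_{Tv}-kT\int u_T\,d\gamma_{Tv}-C .$$
Divide by $T$ and use Lemma \ref{lem-cell}(3). We obtain $x_j\leq v(s_0s_j)+kg(v)$ for all $v$. Therefore
$$x_j\leq\lambda_g(s_0s_j)+k_0\sup|g| .$$
The sections $s_0s_j$ of $(k+k_0)H$ are linearly independent, and $N'_k/N_{k+k_0}\to1$. Completing them to a basis, we find
$$\frac1{kN'_k}\sum_jx_j\leq\V(g)+\de'_k ,$$
where $\de'_k\to0$ depends only on $k$ and $g$. Together with \eqref{eq:quant}, this proves the lemma.
\end{proof}

The next lemma shows that this bound is sharp.

\begin{lemma}\label{lem-lower}
Let $g$ be bounded and continuous on $S$, and let $\de>0$. There are a bounded continuous function $g'\leq g$ and, for large $T$, uniformly bounded $\beta_\tau$-PSH functions $\Psi_T$, such that $\Psi_T-\tau\psi_\e$ has profile $g'$ and
$$\liminf E_T(\Psi_T)\geq\V(g)-\de .$$
\end{lemma}

\begin{proof}
Take $k$ large and divisible, and choose a basis of $H^0(kH)$ on the generic fiber which is adapted to $\lambda_g$. After clearing denominators, it consists of sections $s_j\in H^0(X',kH+k'f^*A)$ for some $k'$. On a very general fiber these restrict to an adapted basis, with the same values $v(s_j)$ and $\lambda_j=\lambda_g(s_j)$. Put
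$$u_T=\frac1{kT}\log\Big(e^{kT(\inf g-1)}+\sum_j|s_j|^2e^{T\lambda_j}\Big),\qquad g'(v)=\max_j\frac{\lambda_j-v(s_j)}k .$$
The functions $u_T$ are smooth and uniformly bounded. The $s_j$ have no common zero on a very general fiber. So on such a fiber the first term in the logarithm is negligible, and $\inf g\leq g'\leq g$. By Lemma \ref{lem-cell}, $u_T$ has profile $g'$.

Let $\Theta_0=\theta+\frac{k'}k\chi$ and $\Theta_1=\Theta_0+T\,dd^cu_T$. Both forms are semi-positive. Let $\tau'=\tau-k'/(kT)$ and $\Psi_T=\tau'\psi_\e+u_T$. Then
$$\beta_\tau+dd^c\Psi_T=\tau'\chi_\e+T^{-1}\Theta_1,\qquad\beta_\tau+dd^c(\tau'\psi_\e)=\tau'\chi_\e+T^{-1}\Theta_0 .$$
So $\Psi_T$ is $\beta_\tau$-PSH, and $\Psi_T-\tau\psi_\e$ also has profile $g'$.

Expand $E_T(\Psi_T)-E_T(\tau'\psi_\e)$ in powers of $\chi_\e$. Terms with more than $\kappa$ factors $\chi_\e$ vanish. Terms with fewer factors are integrals of $u_T$ against positive measures of mass $O(T^{-r-1})$, and are negligible by \eqref{eq:vol}. For the remaining terms we use
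$$\sum_i\binom il\binom{n-i}{r-l}=\binom{n+1}{r+1}=\frac{n+1}{r+1}\binom nr .$$
Since $E_T(\tau'\psi_\e)\to0$, the result is
$$E_T(\Psi_T)=\int_{Y^\circ}T^{-1}E_{X'_y}(Tu_T)\,d\varpi(y)+o(1).$$
As $T\to\infty$ the integrand converges, for very general $y$, to the inner limit in \eqref{eq:slope}. This limit lies between $\inf g$ and $\sup g$. By \eqref{eq:slope} and dominated convergence, its integral exceeds $\V(g)-\de$ when $k$ is large.
\end{proof}

\subsection{Convergence of the scheme}

Put $c_j=\big(\binom nr\tau_j^\kappa V_F\big)^{-1}$ and $g_0=0$.

\begin{theorem}\label{thm-step}
For $j=1,\dots,N$ in turn, the functional
$$\D_j(g)=\V(g)-I_j(g),\qquad I_j(g)=hc_j\int_Se^{(g-g_{j-1})/h-\e\ell}\,dv ,$$
has a unique maximizer $g_j$ among bounded continuous functions. It is convex on each orthant, and $\Phi_{j,T}-\tau_j\psi_\e$ has profile $g_j$.
\end{theorem}

\begin{proof}
Put $u_j=\Phi_j-\tau_j\psi_\e$. Assume by induction that $u_{j-1}$ has profile $g_{j-1}$, and take $\tau=\tau_j$. By \eqref{eq:scheme}, \eqref{eq:P} and \eqref{eq:vol},
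\begin{equation}\label{eq:step}
\ma_T(\Phi_j)=(1+O(1/T))\,c_j\,e^{(u_j-u_{j-1})/h}P_T .
\end{equation}
For a bounded $\beta_\tau$-PSH function $\Psi$, put $x=(\Psi-\Phi_j)/h$ and
$$\D_T(\Psi)=E_T(\Psi)-h\int e^{x}\,\ma_T(\Phi_j).$$
By (P3),
\begin{equation}\label{eq:strict}
\D_T(\Phi_j)-\D_T(\Psi)\geq h\int(e^x-1-x)\,\ma_T(\Phi_j)\geq0 .
\end{equation}
For a uniformly bounded family $\Psi_T$, equation \eqref{eq:step} and the induction hypothesis give
\begin{equation}\label{eq:DT}
\D_T(\Psi_T)=E_T(\Psi_T)-hc_j\int e^{(\Psi_T-\tau\psi_\e-g_{j-1}\circ\Log_T)/h}dP_T+o(1).
\end{equation}

Let $m=\sup\D_j$. Given $g$ and $\de$, take $g'$ and $\Psi_T$ from Lemma \ref{lem-lower}. Then
\begin{equation}\label{eq:low}
\liminf\D_T(\Psi_T)\geq\D_j(g)-\de+\big(I_j(g)-I_j(g')\big),
\end{equation}
and the last bracket is nonnegative. With \eqref{eq:strict}, this gives $\liminf\D_T(\Phi_j)\geq m$.

For the opposite inequality, apply Lemma \ref{lem-upper} to $\Phi_j$. By \eqref{eq:DT} we have $\D_T(\Phi_j)\leq\int J_T\,d\varpi+o(1)$, where
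$$J_T(y)=e_T(y)-hc_j\int_{X'_y}e^{(u_j-g_{j-1}\circ\Log_T)/h}d\sigma_{T,y}.$$
Fix a very general $y$ and a subsequence realizing $\limsup J_T(y)$. The functions $v\mapsto\int u_j\,d\gamma_{Tv}$ are uniformly bounded, and by Lemma \ref{lem-cell}(2) they are within $C/T$ of convex functions. So a further subsequence converges locally uniformly on $S$ to a bounded convex function $g^y$.

By Lemma \ref{lem-upper}, the first term of $J_T(y)$ has upper limit at most $\V(g^y)$. By Lemma \ref{lem-cell}(1), Jensen's inequality for $\gamma_{Tv}$, and Fatou's lemma, the subtracted term has lower limit at least $I_j(g^y)$. Hence
$$\limsup J_T(y)\leq\D_j(g^y)\leq m .$$
The functions $J_T$ are uniformly bounded above, so Fatou's lemma gives
$$m\leq\liminf\D_T(\Phi_j)\leq\limsup\D_T(\Phi_j)\leq\int\limsup J_T\,d\varpi\leq m .$$
Thus $\D_T(\Phi_j)\to m$, and for almost every $y$ the convex function $g^y$ is a maximizer.

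Now let $g$ be any maximizer. By \eqref{eq:strict} and \eqref{eq:low},
$$I_j(g)-I_j(g')\leq\de,\qquad\limsup\,h\int(e^x-1-x)\,\ma_T(\Phi_j)\leq\de ,$$
where $x=(\Psi_T-\Phi_j)/h$. Since $g'\leq g$, the first inequality shows that $g'\to g$ in measure as $\de\to0$. Since $\ma_T(\Phi_j)\geq C^{-1}P_T$, the second shows that $\Psi_T-\Phi_j\to0$ in $P_T$-measure as $T\to\infty$ and then $\de\to0$. So the bounded family $u_j$ has profile $g$. A profile is unique, and therefore so is the maximizer.
\end{proof}

\section{Proof of Theorem \ref{thm-main1}}

\subsection{Convergence of the approximate flows}

\begin{proposition}\label{prop-app}
Fix $\e$. As $N\to\infty$, the functions $g_N$ of Theorem \ref{thm-step} converge uniformly to a bounded convex function $g^\e$, and $\Phi^\e_T(1)-\psi_\e$ has profile $g^\e$. With $c^\e=\sup g^\e$, we have
$$\Phi^\e_T(1)\to\psi_\e+c^\e\quad\text{in }L^1(X'),\qquad g^\e(v)\to c^\e\quad\text{as }v\to0 .$$
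\end{proposition}

\begin{proof}
By Proposition \ref{prop-scheme} and Theorem \ref{thm-step}, $\sup|g_N-g_{N'}|\leq CN^{-1/4}$ for $N'\geq N$. The same two results show that $u_T=\Phi^\e_T(1)-\psi_\e$ has the limit $g^\e$ as its profile.

Every sequence $T\to\infty$ has a subsequence along which, for almost every $y$,
$$\int|u_T-g^\e\circ\Log_T|\,d\sigma_{T,y}\to0 .$$
Fix such a $y$. By Lemma \ref{lem-cell}(1), $\int u_T\,d\gamma_{Tv}\to g^\e(v)$ in measure on $S$. By approximate convexity, this convergence is locally uniform. Applying Lemma \ref{lem-cell}(2) to $Tu_T$, we get for every $v\in S$
$$g^\e(v)\leq\liminf\sup_{X'_y}u_T\leq\limsup\sup_{X'_y}u_T\leq g^\e(v)+C|v| .$$
Hence $\sup_{X'_y}u_T\to c^\e$, and $g^\e(v)\to c^\e$ as $v\to0$.

Since $Tu_T$ is $\theta$-PSH on $X'_y$, we also have $\int_{X'_y}(\sup_{X'_y}u_T-u_T)\,dV\leq C/T$. So $u_T\to c^\e$ in $L^1$ on almost every fiber. As $u_T$ is uniformly bounded, it converges in $L^1(X')$.
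\end{proof}

\subsection{Completion of the proof}

Propositions \ref{prop-sandwich} and \ref{prop-app} give
$$\limsup_{T\to\infty}\|\Phi_T(1)-\psi_\e-c^\e\|_{L^1}\leq C\e ,$$
with $C$ independent of $\e$. By Lemma \ref{lem-can}, $\psi_\e\to\psi$ in $L^1$. So $c^\e$ converges to some constant $c$, and $\Phi_T(1)\to\psi+c$ in $L^1$. This is the first claim of (1). Taking $dd^c$, we get $\omega(t)/t\to f^*\omega_{can}$.

The equation \eqref{eq:can} does not involve $H$. If $\chi$ is replaced by $\chi+dd^cw$, then $\mu_Y$ is multiplied by a constant times $e^w$, and $\omega_{can}$ does not change. So $\omega_{can}$ depends only on $(X,\Delta)$.

For (2), put $\varrho_T=T^{d-\kappa}\omega(T)^n/\mu$. For the approximate flow, the corresponding density is $e^{\dot\Phi^\e_T(1)+\e\xi}$. The argument for \eqref{eq:super}, with $j=h=1$, gives $\dot\Phi^\e_T(1)\leq\Phi^\e_T(1)+n$. Semi-concavity also bounds $\dot\Phi^\e_T(1)$ on both sides by difference quotients.

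For fixed $T$, we have $\Phi^\e_T\to\Phi_T$ locally uniformly off $G$ as $\e\to0$. By Bedford-Taylor continuity, we obtain $\varrho_T\leq C$ and, for $0<\de<1/2$,
\begin{equation}\label{eq:dq}
\frac{\Phi_T(1+\de)-\Phi_T(1)}\de-n\de\leq\log\varrho_T\leq\frac{\Phi_T(1)-\Phi_T(1-\de)}\de+n\de .
\end{equation}
By \eqref{eq:rescale},
\begin{equation}\label{eq:self}
\Phi_T(\tau)=\tau\,\Phi_{\tau T}(1)+(\kappa-d)\tau\log\tau .
\end{equation}
So $\Phi_T(\tau)\to\tau(\psi+c)+(\kappa-d)\tau\log\tau$ in $L^1$. Let $T\to\infty$ and then $\de\to0$ in \eqref{eq:dq}. We find that $\log\varrho_T\to\psi+c+\kappa-d$ in measure. Since $\varrho_T$ is uniformly bounded, (2) follows. \qed

\begin{remark}
The constant $c$ is determined by a very general fiber. Let $c_F$ be the constant of the log Calabi-Yau pair $(X_y,\Delta_y)$ with the measure $\mu_y$. The maximizers in Theorem \ref{thm-step} for $X$ and for the fiber differ by $h\sum_{i\leq j}\log\big(\binom nr\tau_i^\kappa\big)$. Hence $c=c_F+\log\binom nr-\kappa$. If $d=0$, then $\V(g)=g$ and $c_F=\log V_F$.
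\end{remark}

\begin{remark}\label{rk-initial}
Let $\varphi'$ solve the equation in \eqref{eq:ma}, with any initial value, smoothly on a Zariski open set for $t>0$. Suppose that on bounded time intervals $\de a'-C_\de\leq\varphi'\leq C$ for every $\de>0$, with $a'$ as in the proof of Lemma \ref{lem-comp}. The solutions constructed in \cite{CGLS} for ample $H$ have these properties.

Lemma \ref{lem-comp} gives $\varphi'\leq\varphi+C$. Its proof, applied to the subsolutions $w$ of Proposition \ref{prop-sandwich} with $\varphi'$ in place of $\varphi^\nu$, gives
$$\varphi'(t)\geq\alpha\varphi(t/\alpha)+(1-\alpha)(a'-t)+nt\log\alpha-C_\alpha$$
for $0<\alpha<1$. Dividing by $t$, and letting $t\to\infty$ and then $\alpha\to1$, we see that Theorem \ref{thm-main1}(1) holds for $\varphi'$ as well.
\end{remark}

\section{Log Calabi-Yau pairs (proof of Theorem \ref{thm-main2})}

In this section $\kappa=0$ and $\mu_Y=1$. So $b$, $\psi_\e$ and $\psi$ vanish, and $c_j=1/H^n$.

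\subsection{The limit profile}

The family $\Phi^\e_T(1)$ has profile $g^\e$. By Proposition \ref{prop-sandwich}, for $\e'<\e$,
$$g^\e-3\e(\ell+C)\leq g^{\e'}\leq g^\e .$$
So $g^\e$ converges locally uniformly to a function $g$ with $g^\e-3\e(\ell+C)\leq g\leq g^\e$. The function $g$ is convex and bounded above on each orthant, and hence non-increasing in each variable. Letting $v\to0$, we get $c^\e-3C\e\leq\sup g\leq c^\e$, so $\sup g=c$. Together with Theorem \ref{thm-step} and Proposition \ref{prop-app}, this proves (3).

Let $B\subset S$ be compact. On $\Log_T^{-1}(B)$, the measure $T^{-d}\mu$ has bounded mass, and $a/T+\ell\circ\Log_T\to0$ in measure. So we may use $T^{-d}\mu$ in place of $\sigma_T$ for convergence in measure on this set. Part (1) now follows from Propositions \ref{prop-sandwich} and \ref{prop-app}, by letting $T\to\infty$ and then $\e\to0$.

\subsection{Distribution of the volume}

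We have $\Log_{\tau T}=\tau^{-1}\Log_T$. By (1) and \eqref{eq:self}, $\Phi_T(\tau)-\Gamma(\Log_T,\tau)\to0$ in the same sense, where
$$\Gamma(v,\tau)=\tau g(v/\tau)-d\,\tau\log\tau .$$
At almost every $v$ we have $\partial_\tau\Gamma(v,1)=g-v\cdot\nabla g-d$.

Now $\omega(T)^n=\varrho_T\,T^{-d}\mu$ with $\varrho_T\leq C$, and $(\Log_T)_*T^{-d}\mu\to dv$ on compact sets. By \eqref{eq:dq}, the density of any local weak limit of $(\Log_T)_*\omega(T)^n$ lies between
$$e^{(\Gamma(v,1+\de)-\Gamma(v,1))/\de-n\de}\qquad\text{and}\qquad e^{(\Gamma(v,1)-\Gamma(v,1-\de))/\de+n\de}.$$
Letting $\de\to0$, we see that the limit is $e^{g-v\cdot\nabla g-d}dv$.

It remains to show that no mass is lost. Fix $\e$. By Proposition \ref{prop-sandwich} and Lemma \ref{lem-C0},
$$3\e a/T-C_\e\leq\Phi_T(1)\leq C .$$
Put $w=4\e a/T+C+2$. Then, for some $R$ independent of $T$,
$$\{a\geq-T\}\subset\{\Phi_T(1)<w\}\subset\{a>-RT\}.$$
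The middle set is relatively compact in $\{a>-\infty\}$, where both functions are locally bounded. Also $\theta+T\,dd^cw\geq(1-2\e)\theta$. By the comparison principle,
$$\int_{\{a>-RT\}}\omega(T)^n\geq(1-2\e)^n\int_{\{a\geq-T\}}\theta^n\longrightarrow(1-2\e)^nH^n .$$
On $\{a>-RT\}$ we have $\omega(T)^n\leq C\,T^{-d}\mu$, and $T^{-d}\mu\leq e^{\e R}\sigma_T$. By Lemma \ref{lem-cell}(1), there is a compact $B\subset S$ such that, for large $T$, the part of this set outside $\Log_T^{-1}(B)$ has volume at most $\e$.

Since $\e$ is arbitrary and the total volume is at most $H^n$, the measures $(\Log_T)_*\omega(T)^n$ are tight and their limit has mass $H^n$. This completes the proof of Theorem \ref{thm-main2}. \qed

\section{Further Discussions}

Our results concern currents, potentials and volume forms. We do not prove convergence of the metrics when $d>0$, and this is the natural next problem. Suppose that $\kappa=0$ and $d=n$. One expects that on an open subset of $S$ of full measure the profile is smooth and satisfies
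$$n!\det D^2g=e^{\,g-v\cdot\nabla g-n},$$
and that $\omega(t)/t$ collapses with bounded curvature along the tori $\Log_t^{-1}(v)$. This would be a parabolic form of the metric SYZ conjecture. For a toric pair, the Legendre transform turns this equation into $\det D^2u=n!\,e^{u+n}$ on the moment polytope, an equation studied by Cheng-Yau \cite{CY}.

Second, Theorem \ref{thm-main1} describes the potential only up to errors of size $o(t)$. On a log Calabi-Yau pair it therefore does not determine the limit of the unnormalized currents $\omega(t)$. It would be interesting to know whether this limit exists, and whether its Lelong numbers along lc places are given by the slopes of $g$ at the vertex.

Finally, projectivity enters our proof mainly through the filtrations of section 4, and $\omega_{can}$ itself does not depend on $H$. We expect Theorem \ref{thm-main1} to hold for arbitrary \ka\ classes on compact \ka\ lc pairs.

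\end{document}
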